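\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathsf{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{A Multilinear Bogolyubov Argument in Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_1,\dots,G_k$ be arbitrary finite abelian groups and let $A\subseteq G_1\times\dots\times G_k$ have density $\delta$. We show that a bounded number of directional difference operations turn $A$ into a set containing a multilinear analogue of a Bohr set, of codimension $\log^{O_k(1)}(10\delta^{-1})$. We deduce this from a quasipolynomial structure theorem for Freiman multihomomorphisms, valid in any number of variables and in all finite abelian groups. In general groups, results of both kinds were previously known for at most two variables.
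\end{abstract}

\section{Introduction}

Bogolyubov's lemma says that $2A-2A$ contains a large Bohr set whenever $A$ is dense in a finite abelian group $G$. Here the \emph{Bohr set} with frequencies $\Gamma\subseteq\hat G$ and radius $\rho$ is $B(\Gamma;\rho)=\{x\in G: |\gamma(x)|\le\rho\text{ for all }\gamma\in\Gamma\}$, where characters take values in $\T=\mathbb R/\mathbb Z$ and $|\cdot|$ is the distance to zero. Higher order Fourier analysis calls for a version of the lemma in several variables.

Let $X=G_1\times\dots\times G_k$ be a product of finite abelian groups. Points $x,x'\in X$ form an \emph{$i$-pair} if they agree outside the $i$th coordinate. We then write $x-_ix'$ for the point obtained by subtracting their $i$th coordinates and keeping the others. Put
\[\D_iA=\{x-_ix' : x,x'\in A\text{ form an $i$-pair}\},\qquad \D=\D_k\circ\dots\circ\D_1.\]
For two vector spaces over $\mathbb F_p$, Bienvenu and L\^e~\cite{BL} and Gowers and Mili\'cevi\'c~\cite{GM1} showed that a few of these operations produce a bilinear variety from a dense set. Hosseini and Lovett~\cite{HL} obtained polylogarithmic codimension; see~\cite{PRS} for a better exponent when $p=2$. Mili\'cevi\'c then removed the restriction on the groups.

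\begin{theorem}[Mili\'cevi\'c~\cite{M1}]\label{bil}
If $A\subseteq G_1\times G_2$ has density $\delta$, then a set obtained from $A$ by seven directional difference operations contains
\[\{(x_1,x_2): x_1\in B(\Gamma_1;\rho),\ x_2\in B(\Gamma_2\cup\{L_1(x_1),\dots,L_r(x_1)\};\rho)\},\]
where the maps $L_j\colon B(\Gamma_1;\rho)\to\hat G_2$ are Freiman-linear and $|\Gamma_1|,|\Gamma_2|,r,\log\rho^{-1}\le\log^{O(1)}(10\delta^{-1})$.
\end{theorem}

A stated motivation for Theorem~\ref{bil} was to understand Freiman bihomomorphisms, and through them the uniformity norms, in general groups. Recall that a map on a subset of $X$ is a \emph{Freiman multihomomorphism} if it respects every additive quadruple that lies on an axis-parallel line.

In this paper we treat both the Bogolyubov argument and Freiman multihomomorphisms for every $k$. A general group may have no useful global multilinear maps, so we first have to say what the structured objects are. We use maps that are multilinear up to bounded integer combinations of simpler maps of the same kind. For a finite family $S$ of group elements, let $\spn S_R$ be the set of its integer combinations with coefficients in $[-R,R]$. For a map $L$ on $X$ and an $i$-pair, let
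\[\partial L(x,x')=L(x-_ix')-L(x)+L(x').\]

\begin{definition}\label{frame}
A \emph{frame} on $X$ with values in an abelian group $H$ is a finite family $\cL$ of maps $L\colon X\to H$, each with a \emph{type} $I(L)\subseteq[k]$ and a \emph{height} $h(L)\in\mathbb N$, with the following property. Each $L$ depends only on the coordinates in $I(L)$, and for all $i\in I(L)$ and all $i$-pairs,
\[\partial L(x,x')\in\big\langle L'(x),L'(x') : L'\in\cL,\ h(L')<h(L),\ I(L')\subseteq I(L)\big\rangle_R.\]
The frame has \emph{complexity} at most $d$ if $|\cL|\le d$ and $R\le e^d$. It is \emph{proper} if no type equals $[k]$. We write $\cL(x)$ for the family of values at $x$. A map $\Phi\colon X\to H$ is \emph{multilinear modulo $\cL$}, with co\-ef\-fi\-cients at most $R$, if $\partial\Phi(x,x')\in\spn{\cL(x),\cL(x')}_R$ for all $i$ and all $i$-pairs.
\end{definition}

For example, identify $\mathbb Z/N\mathbb Z$ with $\{0,\dots,N-1\}$. Then the map $x\mapsto\lfloor\alpha x\rfloor$ forms a frame together with the constants $1$ and $\lfloor\alpha N\rfloor$. Frames extend the $E$-linear maps and $E$-bihomomorphisms of~\cite{M3}, whose errors are combinations of constants. Our main result is the following.

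\begin{theorem}[Multilinear Bogolyubov argument in finite abelian groups]\label{main}
Let $A\subseteq X$ have density $\delta$ and let $n=(k^2+9k+2)/2$. There exist $\rho\ge\exp(-\log^{O_k(1)}(10\delta^{-1}))$ and, for each $j\in[k]$, a frame $\cL_j$ on $G_1\times\dots\times G_{j-1}$ with values in $\hat G_j$, of height $O_k(1)$ and complexity $\log^{O_k(1)}(10\delta^{-1})$, such that $\D^nA$ contains the multilinear Bohr variety
\[V(\rho)=\big\{x\in X : x_j\in B(\cL_j(x_1,\dots,x_{j-1});\rho)\text{ for all }j\in[k]\big\}.\]
\end{theorem}

Its proof rests on our second result.

\begin{theorem}[Structure of Freiman multihomomorphisms]\label{multihom}
Let $H$ be a finite abelian group, let $A\subseteq X$ have density $\delta$ and let $\phi\colon A\to H$ be a Freiman multihomomorphism. For some $d\le\log^{O_k(1)}(10\delta^{-1})$, there exist a proper frame $\cL$ of height $O_k(1)$ and complexity at most $d$, and a map $\Phi\colon X\to H$, multilinear modulo $\cL$ with coefficients at most $e^d$, which agrees with $\phi$ on at least $e^{-d}|X|$ points of $A$.
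\end{theorem}

\noindent\textbf{Remark on the conclusion.} The variety $V(\rho)$ has density at least $\rho^{|\cL_1|+\dots+|\cL_k|}$, and $\D_iV(\rho')\subseteq V(K\rho')$ for all $\rho'$, with $K$ quasipolynomial in $\delta^{-1}$. So, up to quasipolynomial losses, Theorem~\ref{main} identifies the smallest dense sets that are approximately closed in all directions. In vector spaces the error terms disappear and we recover varieties in the usual sense.

\begin{corollary}\label{vs}
If the $G_i$ are vector spaces over $\mathbb F_p$, then $\D^nA$ contains the common zero set of $O_{k,p}(\log^{O_{k,p}(1)}(10\delta^{-1}))$ forms, each multilinear in a subset of the variables.
\end{corollary}

\noindent\textbf{A comparison with earlier works and an outline.} For vector spaces, Gowers and Mili\'cevi\'c~\cite{GM2} proved versions of Theorems~\ref{main} and~\ref{multihom} with iterated exponential bounds. Mili\'cevi\'c obtained quasipolynomial bounds for bihomomorphisms~\cite{M2} and recently for all multihomomorphisms~\cite{M4} of vector spaces. The latter proof contains a multilinear argument of Bogolyubov type, so Corollary~\ref{vs} is included mainly as a check on our definitions. Green and Peluse~\cite{GP} have since found polynomial bounds in the inverse theorem for $\mathsf U^4(\mathbb F_p^n)$.

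For general groups, the strongest results we know of are Theorem~\ref{bil} and Mili\'cevi\'c's structure theorem for bihomomorphisms~\cite{M3}, which is the core of his general $\mathsf U^4$ theory. That theorem corresponds to the case $k=2$ of Theorem~\ref{multihom}, in a different normal form: the map is defined on a product of Bohr sets and its errors are combinations of constants. We do not discuss the symmetry argument that leads from such theorems to uniformity norms.

The proof in~\cite{M4} depends on partition rank and on an extension theory for multilinear varieties, both specific to vector spaces. We replace these tools, and also the algebraic regularity lemma of~\cite{M1}, by one observation. Fix a set $E\subseteq G$ and sample polylogarithmically many elements of $G$. With high probability, $E$ has the expected density in \emph{every} dense approximate subgroup that contains the sample. Making the lines of a variety contain the sample only costs constraints in fewer variables, so no iteration is needed.

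To prove Theorem~\ref{multihom}, we apply induction in each row, obtaining maps that are additive in the last variable up to errors that depend arbitrarily on that variable. We show that these errors can either be removed or be placed in a single frame. An argument of Balog--Szemer\'edi--Gowers type and the sampling observation then give a map on all of $X$. Theorem~\ref{main} follows by treating the coordinates one at a time.

Several ideas are borrowed. The plan of completing a family of maps indexed by one variable is from~\cite{M2,M3,M4}. Separating linear errors from generic ones resembles the sunflower argument of Green, Tao and Ziegler~\cite{GTZ} and the analysis of coboundaries in~\cite{GP}. Pigeonholing over small subfamilies of a long list of maps is due to Hosseini and Lovett~\cite{HL}. We also use sampling by subset sums, as in~\cite{GL}, selection by random characters, as in~\cite{Gow}, and majority decoding, as in~\cite{BLR}.

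\medskip
\noindent\textbf{Organization of the paper.} Sections~\ref{secBohr} and~\ref{secFrames} contain basic facts about Bohr sets and frames. Sampling is introduced in Section~\ref{secSample} and used in Section~\ref{secRepair} to correct almost multilinear maps. Section~\ref{secFam} concerns families of frames. Theorem~\ref{multihom} is proved in Section~\ref{secHom} and Theorem~\ref{main} in Section~\ref{secBog}.

\section{Bohr sets and approximate homomorphisms}\label{secBohr}

\noindent\textbf{Conventions on bounds.} Fix a parameter $d\ge2$; in the main proofs, $d=\log(10\delta^{-1})$. A number is \emph{moderate} if it is at most $\exp(d^{O(1)})$, and \emph{noticeable} if it is at least $\exp(-d^{O(1)})$. A set is \emph{dense} if its density is noticeable. All frames have complexity $d^{O(1)}$ and height $O(1)$. We write $\spn S$ for $\spn S_R$ with some moderate $R$, which may increase from line to line. Implied constants in a conclusion depend only on the number of variables and on the constants in the hypotheses. They never depend on the groups or on the points considered.

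The first tool is Sanders's Bogolyubov--Ruzsa lemma~\cite{San}, in the robust form due to Schoen and Sisask~\cite{SS}. The statement below combines the robust Bogolyubov--Ruzsa theorem in \cite[\S3]{M1} with the proposition on Bohr sets inside coset progressions in \cite[\S4]{M1}.

\begin{theorem}\label{sanders}
If $Y\subseteq G$ is dense, then there is a Bohr set with $d^{O(1)}$ frequencies and noticeable radius, each element of which has at least $\eta|G|^3$ representations as $y_1-y_2+y_3-y_4$ with $y_i\in Y$, where $\eta$ is noticeable.
\end{theorem}

We also use the fact that a partial map from $G$ to a finite abelian group which respects $\eta|G|^3$ additive quadruples, with $\eta$ noticeable, is a Freiman homomorphism on a dense set. This is contained in the inverse theorem for approximate homomorphisms in \cite[\S3]{M1}.

\begin{lemma}\label{cs}
Let $\phi\colon\Omega\to H$, where $\Omega\subseteq G$, and let $\cA(u),\cB(v)\subseteq H$ have moderate size for all $u,v\in G$. Suppose that $u+v\in\Omega$ and $\phi(u+v)\in\cA(u)+\cB(v)$ for a dense set of pairs $(u,v)$. Then $\phi$ is a Freiman homomorphism on a subset of $\Omega$ that is dense in $G$.
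\end{lemma}

\begin{proof}
Choosing $a(u)\in\cA(u)$ and $b(v)\in\cB(v)$ at random, we obtain $\phi(u+v)=a(u)+b(v)$ on a bipartite graph of noticeable density $\beta$. This graph has at least $\beta^4|G|^4$ four-cycles. Each gives a respected quadruple, and a quadruple arises at most $|G|$ times.
\end{proof}

We identify $H$ with the dual of $\hat H$, so a family $S$ in $H$ defines Bohr sets $B(S;\rho)\subseteq\hat H$, of density at least $\rho^{|S|}$ \cite[Lemma 4.20]{TV}. For $\rho\le1/2$, put
\[w_{S,\rho}(\chi)=\prod_{s\in S}\max\{0,1-|\chi(s)|/\rho\}.\]
This function has mean at least $(\rho/4)^{|S|}$. The triangle function has non-negative Fourier coefficients which sum to $1$, and the $n$th is at most $(\pi^2\rho n^2)^{-1}$. Hence, with $e(t)=\exp(2\pi it)$,
\begin{equation}\label{cutoff}
w_{S,\rho}(\chi)=\E\, e\Big(\chi\Big(\sum_{s\in S}n_ss\Big)\Big)
\end{equation}
for independent random integers $n_s$ with $\mathbb P(|n_s|>R)\le(\rho R)^{-1}$. In particular, if $|S|\le d^{O(1)}$ and $\rho$ is noticeable, then every $\xi$ at which $\hat w_{S,\rho}$ is noticeable lies in $\spn S$.

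\begin{lemma}\label{dual}
Let $|S|\le d^{O(1)}$ and let $\rho$ be noticeable. If $|\chi(\xi)|\le1/6$ for all $\chi\in B(S;\rho)$, then $\xi\in\spn S$.
\end{lemma}

\begin{proof}
We have $\hat w_{S,\rho}(\xi)\ge\frac12(\rho/4)^{|S|}$.
\end{proof}

\begin{lemma}\label{gens}
Any set $T\subseteq\spn S_R$ has a subset $T_0$ of size $O(|S|\log(2|S|R))$ with $T\subseteq\spn{T_0}_1$.
\end{lemma}

\begin{proof}
Take $T_0$ maximal with distinct subset sums. Its size $t$ satisfies $2^t\le(2tR+1)^{|S|}$.
\end{proof}

\section{Basic properties of frames}\label{secFrames}

A union of frames is a frame. So is the subfamily of a frame consisting of the maps whose types lie in a given down-set. If $\Phi$ is multilinear modulo $\cL$, then $\cL\cup\{\Phi\}$ is a frame, with $\Phi$ given type $[k]$ and a new top height.

\medskip
\noindent\textbf{Expansion.} Suppose that $u,u_1,\dots,u_t$ lie on a line in direction $i$, that $1\le t\le d^{O(1)}$, and that $u=\sum_s\epsilon_su_s$ along this line, with $\epsilon_s\in\{-1,0,1\}$. Then for $L\in\cL$ with $i\in I(L)$,
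\begin{equation}\label{expand}
L(u)-\sum_s\epsilon_sL(u_s)\in\spn{L'(u_1),\dots,L'(u_t):h(L')<h(L)}.
\end{equation}
In particular, $\spn{\cL(u)}\subseteq\spn{\cL(u_1),\dots,\cL(u_t)}$. For differences, including $0=u_1-u_1$, this is the definition. For sums, apply the definition to $(u_1+u_2,u_2)$ and use induction on the height. Each further term multiplies the coefficient bound by a moderate factor. We use~\eqref{expand} without comment.

\medskip
\noindent\textbf{Slices.} Let $Z=(Z_1,\dots,Z_k)$, where $Z_i$ is a family of $d^{O(1)}$ elements of $G_i$. The \emph{$Z$-slices} of a map are obtained by fixing any set of coordinates, the $i$th at an element of $Z_i$. A slice is \emph{proper} if at least one coordinate is fixed. Let $\cL^Z\supseteq\cL$ consist of all $Z$-slices of members of $\cL$. This is a frame: heights are unchanged, and the fixed coordinates are removed from the types.

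\begin{lemma}\label{restrict}
If $\cL$ is a frame and $A\subseteq X$ is dense, then $A$ has a dense subset on which every member of $\cL$ is a Freiman multihomomorphism.
\end{lemma}

\begin{proof}
We treat the directions in turn. Consider a line in direction $i$ on which the current set is dense, and let $\mathbf L$ be the vector of maps whose type contains $i$. For $a,b$ in this set,
\[(1+P)\mathbf L(a)=\mathbf L(a-b)+(1+Q)\mathbf L(b)+c,\]
where $P,Q$ are strictly triangular integer matrices with moderate entries, and $c$ lies in a set of moderate size determined by the line. Fix a triple $(P,Q,c)$ that occurs for a dense set of pairs. By Lemma~\ref{cs}, $(1+P)\mathbf L$ is a Freiman homomorphism on a dense subset. So is $\mathbf L$, since $1+P$ is invertible over $\mathbb Z$.
\end{proof}

\begin{lemma}\label{lower}
Assume Theorem~\ref{multihom} for at most $s$ variables, and let $\cD$ be a down-set of subsets of $[k]$ of size at most $s$. Let $g$ be a Freiman multihomomorphism on a dense set $A\subseteq X$, of the form $g(x)=\sum_{I\in\cD}g_I(x_I)$. Then there is a frame $\cF$ with types in $\cD$ such that $g(x)\in\spn{\cF(x)}$ on a dense subset of $A$.
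\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, there are $z\in X$ and a dense set of $x$ such that $(x_I,z_{I^c})\in A$ for all $I\subseteq[k]$. For such $x$, inclusion--exclusion gives
\[g(x)=\sum_{J\in\cD}\sum_{I\subseteq J}(-1)^{|J\setminus I|}g(x_I,z_{I^c}),\]
because the inner sum vanishes when $J\notin\cD$. For each $I\in\cD$ in turn, apply Theorem~\ref{multihom} to $x_I\mapsto g(x_I,z_{I^c})$ on the set of those $x_I$ above which the current set is dense. Keep only the points above the resulting set of agreement. The union of the frames $\cL\cup\{\Phi\}$ so obtained is the required $\cF$.
\end{proof}

\section{Quasirandomness by sampling}\label{secSample}

A \emph{sample} in $G$ is a sequence $Z=(z_1,\dots,z_m)$ of independent uniform elements. Let $\sigma_Z$ be the distribution of a uniformly random subset sum of $Z$. A probability measure on $G$ is \emph{$\kappa$-smooth} if it equals $\lambda*\sigma_Z$ for a probability measure $\lambda\le(\kappa|G|)^{-1}$. Translates of $\kappa$-smooth measures are $\kappa$-smooth.

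\begin{lemma}\label{sample}
Let $E\subseteq G^\ell$ have density $\alpha$ and put $F(y)=\sigma_Z^{\otimes\ell}(E-y)$. Then $\E_Z\E_y|F(y)-\alpha|^2\le2^{-m}$. Consequently, with probability at least $1-\theta$, all $\kappa$-smooth measures $\mu_1,\dots,\mu_\ell$ satisfy
\begin{equation}\label{equi}
|(\mu_1\times\dots\times\mu_\ell)(E)-\alpha|\le(2^m\theta\kappa^\ell)^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $\gamma\neq0$ we have $\E_Z|\hat\sigma_Z(\gamma)|^2=(\E_z|1+e(\gamma(z))|^2/4)^m=2^{-m}$. The first assertion follows by Parseval's identity. The second follows from the Markov and Cauchy--Schwarz inequalities.
\end{proof}

When~\eqref{equi} holds we say that $Z$ \emph{equidistributes} $E$. If $\theta$ and $\kappa$ are noticeable, then any prescribed noticeable error is achieved with $m=d^{O(1)}$. In the next lemma it is essential that $\kappa$ does not depend on $m$.

\begin{lemma}\label{smooth}
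Let $\cL$ be a $\T$-valued frame in one variable, on a group $G$, and let $\nu(y)=\max_{L\in\cL}|L(y)|$. For every noticeable $\rho$ there is a noticeable $\kappa$ with the following property. For each $m=d^{O(1)}$ there is a noticeable $\rho'$ such that, if $\nu\le\rho'$ at $z_1,\dots,z_m$, then the set $\{\nu\le\rho\}$ has density at least $\kappa$, contains the support of $\sigma_Z$, and supports a $\kappa$-smooth measure.
\end{lemma}

\begin{proof}
Let $U_h(r)$ be the set where all maps of height at most $h$ have norm at most $r$, with $U_{-1}(r)=G$. The constant maps have norm at most $\rho'$, which we take smaller than all the radii below. Let $K=10|\cL|R$. Partition $U_{h-1}(r/K)$ into at most $(3/r)^{|\cL|}$ cells, on each of which every map varies by at most $r/2$. Differences of elements of one cell lie in $U_h(r)$. By induction on $h$, the set $\{\nu\le r\}$ is dense for every noticeable $r$, with a bound independent of $m$.

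Choose $r\le\rho$ so that $\nu(u),\nu(u')\le r$ implies $\nu(u+u')\le\rho$, and let $\lambda$ be uniform on $\{\nu\le r\}$. If $\rho'$ is small enough, then $\nu\le r$ on the support of $\sigma_Z$, so $\lambda*\sigma_Z$ is as required.
\end{proof}

We say that a \emph{typical} sample has a property if, for each noticeable $\theta$, a sample of suitable size $d^{O(1)}$ has it with probability at least $1-\theta$. On $X$ we take independent samples in all the $G_i$. The properties for which we use this term are preserved when the sample is enlarged. By independent repetition, it therefore suffices to prove them with probability $1/2$.

\begin{lemma}[Elimination]\label{elim}
Let $\cL$ be a frame on $G$ in one variable, let $\ell=O(1)$ and let $K$ be moderate. A typical sample $Z$ has the following property. Whenever $|T|\le K$ and $\xi\in T+\spn{\cL(y_1),\dots,\cL(y_\ell)}_K$ for a proportion at least $1/K$ of all $y\in G^\ell$, we have $\xi\in T+\spn{\cL(z):z\in Z}$.
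\end{lemma}

\begin{proof}
For some $\tau\in T$, the element $\xi-\tau$ lies in $\spn{\cL(y_1),\dots,\cL(y_\ell)}_K$ for all $y$ in a set $E$ of density at least $K^{-2}$. The number of elements of $H$ with this property is moderate. Use $\ell$ sample points as a base point $y\in G^\ell$, and $m$ further points to define $F$. By Lemma~\ref{sample}, $F(y)=0$ with probability at most $2^{-m}K^4$. Otherwise $E$ contains a point whose coordinates are sums of sample points, and we expand. A union bound completes the proof.
\end{proof}

\begin{proposition}\label{spread}
Let $\Phi\colon X\to H$ be multilinear modulo a frame $\cL$, and let $Y=\{x:\Phi(x)\in\spn{\cL(x)}\}$. Put $c_k=10^{-k-1}$. For a typical sample $Z$, the following statements hold.
\begin{itemize}
\item[\textbf{(i)}] If $Y$ has density at least $1-c_k$, then $\Phi(x)\in\spn{\cL^Z(x)}$ for all $x\in X$.
\item[\textbf{(ii)}] If $Y$ is dense, then the same is true after the proper $Z$-slices of $\Phi$ are added to $\cL^Z$.
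\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Proof of (i).} For $j=k,\dots,0$ we find $Y_j\subseteq G_1\times\dots\times G_j$ such that, after slices are added to $\cL$, we have $\Phi(x)\in\spn{\cL(x)}$ whenever $(x_1,\dots,x_j)\in Y_j$. Start with $Y_k=Y$.

Suppose that $Y_j$ is given. For $x\in X$ and $\chi\in\hat H$, the maps $\chi\circ L$ form a $\T$-valued frame on the line through $x$ in direction $j$. Let $\nu$ be as in Lemma~\ref{smooth}, and let $E\subseteq G_j$ be the fibre of $Y_j$ above $(x_1,\dots,x_{j-1})$. For a sufficiently small noticeable $\rho$, the conditions
\[t,\ t+x_j\in E,\qquad \nu(t),\nu(x_j)\le\rho\]
imply $|\chi(\Phi(x))|\le1/6$, as we see by writing $x_j=(t+x_j)-t$. Take $\kappa$ from Lemma~\ref{smooth}. Let $Y_{j-1}$ consist of the points whose fibre $E$ has density at least $9/10$ and is equidistributed by $Z_j$ with error $1/10$.

Suppose that $x$ lies above $Y_{j-1}$ and that $\chi\in B(\cL^{Z_j}(x);\rho')$. Then $\{\nu\le\rho\}$ supports a $\kappa$-smooth measure, and $t$ drawn from it satisfies the conditions above with probability at least $3/5$. By Lemma~\ref{dual}, $\Phi(x)\in\spn{\cL^{Z_j}(x)}$.

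With probability at least $1-1/(2k)$, equidistribution fails for at most a proportion $c_k$ of fibres. The densities $\epsilon_j$ of the complements of the $Y_j$ then satisfy $\epsilon_{j-1}\le10\epsilon_j+c_k$. So $\epsilon_0<1$, as required.

\textbf{Proof of (ii).} Apply Lemma~\ref{sample} in the group $X$. With high probability, for all but a proportion $c_k$ of points $x$, some subset sum $s$ of the sample satisfies $x+s\in Y$. Expand $\Phi(x+s)$ and $\cL(x+s)$ one coordinate at a time. This expresses $\Phi(x)$ in terms of $\cL^Z(x)$ and proper slices of $\Phi$. Now apply \textbf{(i)} to the enlarged frame.
\end{proof}

\section{Correcting almost multilinear maps}\label{secRepair}

\begin{proposition}\label{repair}
For every $k\ge0$ and $\gamma\in(0,1)$ there is $\varepsilon>0$ with the following property. Let $\cL$ be a frame on $X$ and let $\Phi\colon X\to H$. Suppose that, for each $i$, we have $\partial\Phi(x,x')\in\spn{\cL(x),\cL(x')}$ for all but a proportion $\varepsilon$ of $i$-pairs. Then, for a typical sample $Z$, there is a map $\Psi$, multilinear modulo $\cL^Z$, such that $\Psi(x)-\Phi(x)\in\spn{\cL^Z(x)}$ for all but a proportion $\gamma$ of points $x$.
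\end{proposition}

Here $\gamma$ is treated as a constant.

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Write points as $(x,y)\in X'\times G$, where $G=G_k$, and put $\beta=\gamma/1000$.

\medskip
\noindent\textbf{Step 1.} Apply the induction hypothesis to the maps $\Phi(\cdot,y)$, with a common sample and with a much smaller constant in place of $\gamma$. This gives maps $M_y$; we set $M_y=0$ when it does not apply. Then apply Proposition~\ref{spread}(i), again with a common sample, to the maps $M_{u-u'}-M_u+M_{u'}$. Add all the slices to $\cL$.

Call $y$ \emph{good} if $M_y$ is multilinear modulo $\cL(\cdot,y)$ and $M_y(x)-\Phi(x,y)\in\spn{\cL(x,y)}$ for all but a proportion $\beta$ of $x$. Call $(u,u')$ \emph{good} if $u,u',u-u'$ are good and
\[M_{u-u'}(x)-M_u(x)+M_{u'}(x)\in\spn{\cL(x,u),\cL(x,u')}\quad\text{for all }x\in X'.\]
If $\varepsilon$ is small enough, Markov's inequality shows that, with probability at least $3/4$, all but a proportion $\beta$ of pairs are good.

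\medskip
\noindent\textbf{Step 2.} For $\omega=(x,\chi)\in X'\times\hat H$, put
\[\nu_\omega(y)=\max_{L\in\cL}|\chi(L(x,y))|,\qquad\Delta_\omega(y,u)=\chi\big(M_{u+y}(x)-M_u(x)\big).\]
Let $R$ be a sufficiently large moderate number. Then $\nu_\omega(u\pm u')\le R\max\{\nu_\omega(u),\nu_\omega(u')\}$. Moreover, if $(u,u')$ and $(u+y,u'+y)$ are both good, then
\begin{equation}\label{twopairs}
|\Delta_\omega(y,u)-\Delta_\omega(y,u')|\le R\max\{\nu_\omega(y),\nu_\omega(u),\nu_\omega(u')\}.
\end{equation}

We choose parameters in the following order. Put $\rho_1=1/(20R^2)$. Let $\kappa_1$ be $2^{-|\cL|}$ times the number given by Lemma~\ref{smooth} for the radius $\rho_1/2$. Put $\rho_2=c\kappa_1/R^2$, where $c$ is a small absolute constant. Let $\kappa\le\kappa_1$ be given by Lemma~\ref{smooth} for the radius $\rho_2$ and a union of three frames of the form $\chi\circ\cL(x,\cdot)$. Below, smooth means $\kappa$-smooth. Take a sample $Z$ in $G$ that equidistributes any given subset of $G$ or $G^2$ with error $\beta$, except with probability $\beta/100$. With probability at least $3/4$, it equidistributes the set of good pairs, and also the sets $E_y=\{u:(u+y,u)\text{ is good}\}$ for all but a proportion $\beta$ of $y$. Finally, let $\rho_3\le\rho_2$ be small enough to serve as $\rho'$ in both uses of Lemma~\ref{smooth}.

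Say that $\omega$ is \emph{small at $y$} if $\nu_\omega\le\rho_3$ on $Z\cup\{y\}$. In that case, fix a smooth measure $\mu_\omega$ on $\{\nu_\omega\le\rho_2\}$. If $u,u'$ are drawn independently from any two smooth measures, then~\eqref{twopairs} holds with probability at least $1-4\beta$. So there is $T_\omega(y)\in\T$ that is within $R\rho_2$ of $\Delta_\omega(y,u')$ with probability at least $1-4\beta$ when $u'\sim\mu_\omega$. Using~\eqref{twopairs} again, for every $\rho\ge\rho_2$ and every smooth $\mu$ supported on $\{\nu_\omega\le\rho\}$, we get
\begin{equation}\label{majority}
\mathbb P_{u\sim\mu}\big(|\Delta_\omega(y,u)-T_\omega(y)|\le2R\rho\big)\ge1-8\beta.
\end{equation}

It follows that $T$ is additive in $\chi$, in $y$, and in each coordinate of $x$, with error $O(R^2\rho_2)\le\kappa_1/1000$, whenever the three values involved are defined. Indeed, draw $u$ from a smooth measure on which all the relevant functions $\nu_\omega$ are at most $\rho_2$, and apply~\eqref{majority} three times. For $\chi$, the expression $\Delta$ is exactly additive. For $y$, use $\Delta(y,u)=\Delta(y-y',u+y')+\Delta(y',u)$ and the fact that the law of $u+y'$ is smooth. For a coordinate of $x$, use the fact that $u$ and $u+y$ are both good with probability at least $1-4\beta$.

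\medskip
\noindent\textbf{Step 3.} Fix $(x,y)$ and write $T(\chi)=T_{(x,\chi)}(y)$. We show that $T$ comes from an element of $H$. Let $S=\cL^Z(x,y)$ and $w(u,\chi)=w_{\cL(x,u),\rho_1}(\chi)$. For $\chi\in B(S;\rho_3)$ we have $\E_uw(u,\chi)\ge\kappa_1$. Normalize $w(\cdot,\chi)$ to a probability measure and convolve it with $\sigma_Z$. The result is smooth and is supported on $\{\nu_\omega\le R\rho_1\}$. Since $2R^2\rho_1=1/10$, inequality~\eqref{majority} gives
\[\operatorname{Re}\,\E_u\E_{s\sim\sigma_Z}\,w(u,\chi)\,e\big(T(\chi)-\Delta_\omega(y,u+s)\big)\ge\kappa_1/2.\]
Average this over $\chi$ in a regular Bohr set $B_0$ with frequencies $S$ and radius in $[\rho_3/4,\rho_3/2]$, which exists by \cite[Lemma 4.25]{TV}. Expanding $w$ by~\eqref{cutoff}, we find $\xi\in H$ with
\[\big|\E_{\chi\in B_0}e(T(\chi)-\chi(\xi))\big|\ge\kappa_1/2.\]
By regularity, there is a noticeable $\rho_4\le\rho_3/2$ such that translating $B_0$ by any $\chi'\in B(S;\rho_4)$ changes this average by at most $\kappa_1/500$. By additivity, the translation multiplies it by $e(T(\chi')-\chi'(\xi))$, up to an error $2\pi\kappa_1/1000$. Setting $\Psi(x,y)=\xi$, we conclude that
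\begin{equation}\label{extract}
|T_{(x,\chi)}(y)-\chi(\Psi(x,y))|\le1/100\quad\text{for all }\chi\in B(\cL^Z(x,y);\rho_4).
\end{equation}

\noindent\textbf{Step 4.} Let $p,p'$ be an $i$-pair in $X'\times G$, and let $\chi$ lie in a Bohr set with frequencies $\cL^Z(p)\cup\cL^Z(p')$ and sufficiently small noticeable radius. Then~\eqref{extract} applies at $p$, $p'$ and $p-_ip'$, so $|\chi(\partial\Psi(p,p'))|\le1/6$. By Lemma~\ref{dual}, $\Psi$ is multilinear modulo $\cL^Z$.

For all but a proportion $11\beta$ of $y$, the set $E_y$ is equidistributed and has density at least $9/10$. Such $y$ are good. Given $x$ and $\chi\in B(\cL^Z(x,y);\rho_4)$, some $u\in E_y$ in the support of $\mu_\omega$ satisfies the inequality in~\eqref{majority} with $\rho=\rho_2$. For this $u$ we also have $|\Delta_\omega(y,u)-\chi(M_y(x))|\le R\rho_2$. By~\eqref{extract} and Lemma~\ref{dual}, $\Psi(x,y)-M_y(x)\in\spn{\cL^Z(x,y)}$. Since $12\beta\le\gamma$, we are done.
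\end{proof}

\section{Families of frames}\label{secFam}

Consider frames $\cJ_a$ that depend arbitrarily on $a\in G$. We show that those elements of their spans which take part in additive relations are captured by a short list of frames in which $a$ is one of the variables. Let $W$ be a product of $O(1)$ groups. For a down-set $\cD$ of sets of coordinates of $W$, let $\cD^+$ consist of the members of $\cD$, with or without the coordinate of $G$ added.

\begin{proposition}\label{sunflower}
Suppose that the members of $\cD$ have size at most $s$, and assume Theorem~\ref{multihom} for at most $s+1$ variables. Let $\cJ_a$, $a\in G$, be frames on $W$ with types in $\cD$, and let $K$ be moderate. Then there are a moderate $R$ and frames $\cF_a$ on $W\times G$ with types in $\cD^+$, of which only a moderate number are distinct, with the following property. For any sets $\cA(w,u),\cB(w,v)\subseteq H$ of size at most $K$, the inclusion
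\[\spn{\cJ_{u+v}(w)}_K\cap\big(\cA(w,u)+\cB(w,v)\big)\subseteq\spn{\cF_{u+v}(w,u+v)}_R\]
holds for all but a proportion $1/K$ of triples $(w,u,v)$.
\end{proposition}

\begin{proof}
After padding with zero maps, we may assume that the frames $\cJ_a$ have a common indexing which respects types and heights. For an integer vector $\lambda$, write $\lambda\cJ_a$ for the corresponding combination. Call $\Omega\subseteq W\times G$ \emph{$\lambda$-linear} if $a\mapsto\lambda\cJ_a(w)$ is a Freiman homomorphism on $\{a:(w,a)\in\Omega\}$ for every $w$.

\begin{claim}\label{sunclaim}
For every moderate $K_1$, one can choose $R$ and $\cF_a$ as above so that, whenever $\|\lambda\|_\infty\le K_1$, each $\lambda$-linear set of density at least $1/K_1$ contains a point with $\lambda\cJ_a(w)\in\spn{\cF_a(w,a)}_R$.
\end{claim}

Suppose that the inclusion in the proposition fails too often. Pigeonhole the coefficient vector $\lambda$ of an offending element, and apply Lemma~\ref{cs} for each $w$. This gives a $\lambda$-linear set on which $\lambda\cJ_a(w)\notin\spn{\cF_a(w,a)}_R$, with a noticeable density that does not depend on $R$ or $\cF_a$. So it suffices to prove the claim.

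Let $h_0=O(1)$ bound the heights of the $\cJ_a$ and of the frames produced by Lemma~\ref{lower}. Let $I$ be maximal in $\cD$; if no map has type $I$, delete $I$ from $\cD$. Call the maps of type $I$ with the greatest height the \emph{top maps}, and let $\cJ_a^-$ be the frame obtained by deleting them. We reduce the claim to the claim for frames $\cJ_a'$, consisting of $\cJ_a^-$ and of maps with types strictly inside $I$ and heights at most $h_0$. After $O(1)$ such reductions the frames are empty, and the claim is then trivial.

First we construct a list $\mathfrak F$ of frames. Say that $\cF$ \emph{covers} $(\lambda,w,a)$ if $\lambda\cJ_a(w)\in\spn{\cF(w,a)}_{R_1}$, where $R_1$ is a sufficiently large moderate number. Suppose that some $\lambda$-linear set of density at least $1/(2K_1)$ consists of points not yet covered. Apply Lemma~\ref{restrict} for each $a$, to make $(w,a)\mapsto\lambda\cJ_a(w)$ a Freiman multihomomorphism on a dense subset. Lemma~\ref{lower} then gives a frame with types in $\cD^+$ that covers a dense set of new points, and we add it to $\mathfrak F$. The bounds are the same each time, so the process stops with $|\mathfrak F|$ moderate.

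Call $\lambda$ \emph{active} at $a$ if a single $\cF\in\mathfrak F$ covers $(\lambda,w,a)$ for a proportion at least $1/(4K_1|\mathfrak F|)$ of $w$. By Lemma~\ref{gens}, the vectors active at $a$ are $\{-1,0,1\}$-combinations of $d^{O(1)}$ of them. Let $\cF_a'$ be the union of the frames corresponding to these generators. There is only a moderate number of possibilities for $\cF_a'$.

Let $\lambda$ be a generator, and let $N$ be the contribution of the top maps to $\lambda\cJ_a$. Fix $w_{I^c}$ so that $N(w_I)\in\spn{\cJ^-_a(w),\cF_a'(w,a)}$ for a dense set of $w_I$. Proposition~\ref{spread}(ii), applied in the variables $w_I$, extends this to all $w_I$ at the cost of adding slices. By the maximality of $I$, every map that occurs is either a member of $\cJ_a^-$ or $\cF'_a(\cdot,a)$, or a combination of slices of $\cJ_a\cup\cF_a'(\cdot,a)$ with types strictly inside $I$. Add all slices of this kind, for all generators, to $\cJ_a^-$, and call the result $\cJ_a'$. For every $\lambda$ active at $a$ and every $w$, we now have
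\begin{equation}\label{reduce}
\lambda\cJ_a(w)\in\spn{\cF_a'(w,a)}+\spn{\cJ_a'(w)}.
\end{equation}

Let $\Omega$ be $\lambda$-linear, of density at least $1/K_1$. Its uncovered points have density less than $1/(2K_1)$. Its covered points at which $\lambda$ is inactive have density at most $1/(4K_1)$. So~\eqref{reduce} holds on a dense subset. By pigeonholing, on a further dense subset we have $\lambda\cJ_a(w)=\mu\cF'(w,a)+\lambda'\cJ_a'(w)$, with $\mu$, $\lambda'$ and $\cF'=\cF'_a$ fixed. Applying Lemma~\ref{restrict} to $\cF'$ gives a dense subset that is $\lambda'$-linear. Hence we may take $\cF_a=\cF_a'\cup\cF_a''$, where $\cF''_a$ is given by the claim for the frames $\cJ_a'$ and a sufficiently large moderate parameter.
\end{proof}

\section{Freiman multihomomorphisms}\label{secHom}

\begin{proof}[Proof of Theorem~\ref{multihom}]
We use induction on $k$, the case $k=0$ being trivial. Write $X=X'\times G$, where $G=G_k$. Put $\gamma=c_k/20$, and let $\varepsilon\le\gamma$ be small enough for Proposition~\ref{repair} in $k-1$ and in $k$ variables.

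\medskip
\noindent\textbf{Step 1. Additivity with arbitrary errors.} Apply the induction hypothesis in each dense row of $A$. After shrinking $A$, we may assume that its non-empty rows are dense and that $\phi(x,y)=M_y(x)$ on $A$, where $M_y$ is multilinear modulo a proper frame on $X'$. Set $M_y=0$ for the empty rows.

Counting additive quadruples in the columns of $A$, we find $y_*$ and a dense set $E$ of pairs $(a,b)$ for which the rows indexed by $a,b,a+b-y_*,y_*$ have dense intersection. Put $M^1_y=M^2_y=M_y$ and $M^3_y=M_{y-y_*}+M_{y_*}$. For $(a,b)\in E$, the map $M^1_a+M^2_b-M^3_{a+b}$ vanishes on a dense set.

Apply Proposition~\ref{spread}(ii) with a sample that works for half of these pairs, and discard the other pairs. A slice of a sum is the sum of the slices. So there are proper frames $\cJ_y$ on $X'$ such that each $M^t_y$ is multilinear modulo $\cJ_y$ and
\[M^1_a(x)+M^2_b(x)-M^3_{a+b}(x)\in\spn{\cJ_a(x),\cJ_b(x),\cJ_{a+b}(x)}\]
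for all $(a,b)\in E$ and $x\in X'$.

We call $e=(a,b)\in E$ an \emph{edge}, and $a,b,a+b$ its first, second and third \emph{vertices}. Distributing the error among the three terms, we get maps $Q^t_e$ on $X'$ with
\begin{equation}\label{exactQ}
Q^1_e+Q^2_e=Q^3_e,\qquad Q^t_e(x)-M^t_y(x)\in\spn{\cJ_y(x)},
\end{equation}
where $y$ is the $t$th vertex of $e$.

\medskip
\noindent\textbf{Step 2. Placing the errors in one frame.} The value $Q_e^t(x)$ lies in a set $\cS_y(x)$ of moderate size that depends only on $x$ and on the $t$th vertex $y$. If $e=(a,b)$ and $e'=(a,b+h)$ are edges, then by~\eqref{exactQ},
\[Q^1_e(x)-Q^1_{e'}(x)\in\spn{\cJ_a(x)}\cap\Big(\big(\cS_{a+b}(x)-\cS_{a+b+h}(x)\big)+\big(\cS_{b+h}(x)-\cS_b(x)\big)\Big).\]
For each fixed $h$, this has the form considered in Proposition~\ref{sunflower}, with $u=a+b$ and $v=-b$. Similarly, for an $i$-pair $x,x'$, the element
\[\partial Q^1_e(x,x')=\partial Q^3_e(x,x')-\partial Q^2_e(x,x')\]
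lies in $\spn{\cJ_a(x),\cJ_a(x')}$ and in a sumset of that form. The same holds for the second and third vertices.

For each $i<k$, apply Proposition~\ref{sunflower} on the space $W=X'\times G_i$ of $i$-pairs, to the frames $\cJ_y(x)\cup\cJ_y(x')$. Here $\cD$ consists of the proper subsets of the coordinates of $x$ and those of $x'$, so $s=k-2$ and the induction hypothesis suffices. Each resulting map is a function of $(x,y)$ or of $(x',y)$, so we may regard it as a map on $X$. Let $\cF_y$ be the union of the resulting frames on $X$. Each of its members omits a variable of $X'$. (When $k=1$, all these frames are empty.)

For each $t$ and $y$, choose uniformly an edge $e'$ with $t$th vertex $y$, if there is one, and put $N^t_y=Q^t_{e'}$. Let $\alpha$ be the density of $E$ and let $\tau$ be a small constant. At most a proportion $\tau$ of edges have a $t$th vertex of degree less than $\tau\alpha|G|$. Outside this event, a random edge $e$ and the edge $e'$ chosen at its $t$th vertex have joint density at most $1/(\tau\alpha^2)$ on $G^3$. Also, $e'$ is uniform on $E$. Taking $K\ge(\tau\alpha)^{-2}$ in Proposition~\ref{sunflower}, we find choices such that at least half of the edges $(a,b)$ have the following two properties, with $\cL=\cF_a\cup\cF_b\cup\cF_{a+b}$.
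\begin{itemize}
\item The maps $N^1_a$, $N^2_b$, $N^3_{a+b}$ satisfy the hypothesis of Proposition~\ref{repair} with the frames $\cL(\cdot,a)$, $\cL(\cdot,b)$, $\cL(\cdot,a+b)$ respectively.
\item For all but a proportion $\varepsilon$ of $x$,
\begin{equation}\label{edge}
N^1_a(x)+N^2_b(x)-N^3_{a+b}(x)\in\spn{\cL(x,a),\cL(x,b)}.
\end{equation}
\end{itemize}

Keep a dense set of these edges for which $\cL$ is the same. Correct the maps $N^t_y$ by Proposition~\ref{repair}, setting $N_y^t=0$ where this does not succeed. Then apply Proposition~\ref{spread}(i) to~\eqref{edge}. In both cases use common samples that work for at least half of the edges, and add the slices to $\cL$.

We are left with a dense set of edges $E$ for which~\eqref{edge} holds for \emph{all} $x$. Every $N^t_y$ is multilinear modulo $\cL(\cdot,y)$. Moreover, for every first vertex $a$ and all but a proportion $\gamma$ of $x$,
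\begin{equation}\label{link}
N^1_a(x)-M_a(x)\in\spn{\cJ_a(x),\cL(x,a)}.
\end{equation}
From now on we enlarge $\cL$ only by slices and by frames that do not depend on $y$, so it remains proper. For a tuple $q$ of elements of $G$, we write $\cL(x,q)$ for the union of the families $\cL(x,y)$ over its entries $y$.

\medskip
\noindent\textbf{Step 3. Respecting all additive tuples.} Discard the edges at second vertices of small degree, so that every remaining second vertex has a dense neighbourhood. By the lemma on paths of length three \cite[Corollary 6.20]{TV}, there are dense sets $Y_1,Y_2$ such that each $(a,b)\in Y_1\times Y_2$ admits a dense set of $(a',b')$ with $(a,b'),(a',b'),(a',b)\in E$.

Call $q=(a_1,\dots,a_{12})$ \emph{additive} if $\sum_i(-1)^ia_i=0$, and put $S_q=\sum_i(-1)^iN^1_{a_i}$. Let $\mathcal Z\cong G^{36}$ be the group of tuples $z=(v,(c_i,c_i',c_i'')_{i\le12})$ with $\sum_i(-1)^i(c_i-c_i'+c_i'')=0$. Put
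\[C_z=\sum_i(-1)^i\big(N^3_{c_i}-N^3_{c_i'}+N^3_{c_i''}\big).\]

\begin{claim}\label{bsg}
There are a noticeable $\eta$ and a moderate $R$ such that, for each additive $q\in Y_1^{12}$, a proportion at least $\eta$ of $z\in\mathcal Z$ satisfy
\begin{equation}\label{SC}
S_q(x)-C_z(x)\in\spn{\cL(x,q),\cL(x,z)}_R\quad\text{for all }x\in X'.
\end{equation}
\end{claim}

\begin{proof}[Proof of the claim]
Consider the dense bipartite graph that joins $a$ to $a+b$ whenever $(a,b)\in E$ and $b\in Y_2$. It has a dense set of closed walks of length 12. A walk is determined by its starting point $v$ and its labels $b_1,\dots,b_{12}\in Y_2$, which satisfy $\sum_i(-1)^ib_i=0$. For each $i$, choose a path $(a_i',b_i')$ for the pair $(a_i,b_i)$, and set
\[c_i=a_i+b_i',\qquad c_i'=a_i'+b_i',\qquad c_i''=a_i'+b_i.\]
Since $c_i-c_i'+c_i''=a_i+b_i$, this defines $z\in\mathcal Z$. All the chosen elements are fixed integer combinations of the entries of $q$ and $z$. In particular, distinct choices give distinct $z$, so we get a dense set of $z$.

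Modulo $\spn{\cL(x,q),\cL(x,z)}$, relation~\eqref{edge} along the $i$th path shows that $N^1_{a_i}+N^2_{b_i}$ agrees with $N^3_{c_i}-N^3_{c_i'}+N^3_{c_i''}$. Along the walk it shows that $\sum_i(-1)^iN^2_{b_i}$ vanishes. Adding these relations proves~\eqref{SC}.
\end{proof}

Choose $y_0\in Y_1$, $x_1,\dots,x_m\in X'$ and $\chi_1,\dots,\chi_{m'}\in\hat H$ uniformly and independently. Let
\[U(x,z)=C_z(x)+\spn{\cL(x,z),\cL(x,y_0)}_{12R}.\]
Call $z$ \emph{trivial} if $0\in U(x,z)$ for a proportion at least $1-c_k$ of $x$. Say that $z$ \emph{passes} if each set $U(x_j,z)$ contains an element $\xi$ with $|\chi_l(\xi)|<1/4$ for all $l$. A fixed $\xi\ne0$ has this property with probability at most $(2/3)^{m'}$, and the sets $U(x,z)$ have moderate size. So, for suitable $m,m'=d^{O(1)}$, a non-trivial $z$ passes with probability at most $\eta/100$.

Partition $Y_1$ into a moderate number of cells, on each of which all the functions $y\mapsto\chi_l(N^1_y(x_j))$ and $y\mapsto\chi_l(L(x_j,y))$, for $L\in\cL$, vary by at most $1/(100(1+|\cL|R))$. With positive probability, the cell $Y$ that contains $y_0$ is dense and the non-trivial $z$ that pass have density at most $\eta/4$. Fix such a choice.

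Let $q\in Y^{12}$ be additive, and let $z$ satisfy~\eqref{SC}. In the expression for $S_q(x_j)$ given by~\eqref{SC}, replace each $L(x_j,a_i)$ by $L(x_j,y_0)$. The result lies in $U(x_j,z)$, and its image under each $\chi_l$ has norm at most $12/100$. So $z$ passes.

Apply Proposition~\ref{spread}(i) to the maps $C_z$ for trivial $z$, with a sample that fails for a set of $z$ of density at most $\eta/4$. Add $\cL(\cdot,y_0)$ and the slices to $\cL$. For each additive $q\in Y^{12}$, a proportion at least $\eta/2$ of $z$ now satisfy $S_q(x)\in\spn{\cL(x,q),\cL(x,z)}$ for all $x$.

We eliminate $z$ by applying Lemma~\ref{elim} to the frames $\cL(x,\cdot)$, with a common sample whose slices we add to $\cL$. We call $x$ \emph{good} if this application of the lemma, and the two in the next step, succeed at $x$. The samples may be chosen so that all but a proportion $\varepsilon/10$ of $x$ are good. For good $x$,
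\begin{equation}\label{alltuples}
S_q(x)\in\spn{\cL(x,q)}\quad\text{for every additive }q\in Y^{12}.
\end{equation}

\noindent\textbf{Step 4. Extension to the whole group.} Let $B=B(\Gamma;\rho)$ be the Bohr set given by Theorem~\ref{sanders} for $Y$. A \emph{representation} of $y\in B$ is a tuple $r\in Y^4$ with $r_1-r_2+r_3-r_4=y$. Write $N_r=N^1_{r_1}-N^1_{r_2}+N^1_{r_3}-N^1_{r_4}$.

Let $x$ be good. By~\eqref{alltuples}, applied to a tuple padded with repeated entries, any two representations of $y$ satisfy $N_r(x)-N_{r'}(x)\in\spn{\cL(x,r),\cL(x,r')}$. Fix $r'$ and pigeonhole the coefficients of $\cL(x,r')$. We obtain $\Theta(x,y)\in H$ such that $\Theta(x,y)-N_r(x)\in\spn{\cL(x,r)}$ for a dense set of representations $r$.

Compare these with an arbitrary representation, and eliminate $r_1,r_2,r_3$ by Lemma~\ref{elim}. This gives
\begin{equation}\label{theta}
\Theta(x,y)-N_r(x)\in\spn{\cL(x,r)}\quad\text{for every representation $r$ of $y$}.
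\end{equation}
Set $\Theta(x,y)=0$ when $x$ is not good.

Now combine~\eqref{theta} with~\eqref{alltuples}, and eliminate the representations once more. For good $x$, and $y,y',y-y'\in B$, we obtain
\begin{equation}\label{thetalin}
\Theta(x,y-y')-\Theta(x,y)+\Theta(x,y')\in\spn{\cL(x,y),\cL(x,y')}.
\end{equation}
For the other directions, combine~\eqref{theta} with the multilinearity of $N_r$, and apply Lemma~\ref{elim} to the frames $\cL(x,\cdot)\cup\cL(x',\cdot)$. For all but a proportion $\varepsilon$ of $i$-pairs $x,x'$, and all $y\in B$, this gives
\begin{equation}\label{thetax}
\partial\Theta\big((x,y),(x',y)\big)\in\spn{\cL(x,y),\cL(x',y)}.
\end{equation}

Let $B_0=B(\Gamma;\rho/t)$, where $t$ is chosen below. By Lemma~\ref{sample}, there is a family $g$ of $O(1+|\Gamma|\log(2t/\rho))$ elements such that the translates of $B(\Gamma;\rho/(2t))$ by its subset sums cover more than half of $G$. Taking differences, we get $G=B_0+\spn g_1$. Fix $\pi\colon G\to B_0$, equal to the identity on $B_0$, with $y-\pi(y)\in\spn g_1$ for all $y$.

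The elements $\pi(y-y')-\pi(y)+\pi(y')$ lie in $B(\Gamma;3\rho/t)\cap\spn g_3$. By Lemma~\ref{gens}, they are $\{-1,0,1\}$-combinations of elements $e_1,\dots,e_s$ of this set, where $s=O(|g|\log(2|g|))$. Choose $t=d^{O(1)}$ so that $t\ge3s+2$. Then one passes from $\pi(y)-\pi(y')$ to $\pi(y-y')$ by at most $s$ steps $\pm e_j$, without leaving $B$.

Add to $\cL$ its slices at the elements of $g$. For one representation $r$ of each $\pm e_j$, also add the frame $\{N_r\}\cup\cL(\cdot,r)$, which does not depend on $y$. Then $\Theta(x,\pm e_j)\in\spn{\cL(x,y)}$ for all good $x$ and all $y$. Extend $\Theta$ to $X$ by $\Theta(x,y)=\Theta(x,\pi(y))$. Since $\spn{\cL(x,\pi(y))}\subseteq\spn{\cL(x,y)}$, relations~\eqref{thetalin} and~\eqref{thetax} now hold for all $y,y'\in G$.

Proposition~\ref{repair} therefore applies. After adding slices to $\cL$, we obtain $\Psi$, multilinear modulo $\cL$, such that $\Psi(x,y)-\Theta(x,y)\in\spn{\cL(x,y)}$ outside a set of density $\gamma$.

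\medskip
\noindent\textbf{Step 5. Returning to $\phi$.} Pick $y_1\in Y$ such that $Y'=Y\cap(y_1+B_0)$ is dense. Add $\cL(\cdot,y_1)$, $N^1_{y_1}$ and $\Psi(\cdot,y_1)$ to $\cL$.

Let $a\in Y'$ and put $y=a-y_1$. By averaging, there is $u\in G$ such that $\Psi$ agrees with $\Theta$ modulo $\cL$ at both $(x,u)$ and $(x,u+y)$, for all but a proportion $2\gamma$ of $x$. We use~\eqref{link}, then~\eqref{theta} with the representation $(a,y_1,y_1,y_1)$, and then~\eqref{thetalin}. For all but a proportion $4\gamma$ of $x$, we obtain
\[M_a(x)\equiv N^1_a(x)\equiv\Theta(x,y)\equiv\Theta(x,u+y)-\Theta(x,u)\equiv\Psi(x,y)\equiv\Psi(x,a)\]
modulo $\spn{\cJ_a(x),\cL(x,a),\cL(x,u)}$.

Apply Proposition~\ref{spread}(i) on $X'$, separately for each $a$. For all $x$ this gives
\[M_a(x)-\Psi(x,a)\in\spn{\mathcal P(x),\cK_a(x)},\]
where $\mathcal P$ consists of the members of $\cL$ of type $[k-1]$, and $\cK_a$ is a proper frame on $X'$.

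The rows of $A$ indexed by $Y'$ are dense. Pigeonholing the coefficients, we find a dense subset of $A$ on which $\phi-\Psi$ is a sum of functions that each omit a variable. By Lemma~\ref{restrict}, we may assume that $\Psi$ is a Freiman multihomomorphism there. Lemma~\ref{lower} and one more pigeonholing give a proper frame $\cF$ and a moderate integer vector $\lambda$ such that $\phi=\Psi+\lambda\cF$ on a dense subset of $A$. The map $\Phi=\Psi+\lambda\cF$ is multilinear modulo the proper frame $\cL\cup\cF$, which completes the proof.
\end{proof}

\section{Multilinear Bogolyubov argument}\label{secBog}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A_n=\D^nA$. Any set of the form $\D_iS$ is closed under setting the $i$th coordinate to zero, and every $\D_j$ preserves this property. A set $S$ with this property satisfies $S\subseteq\D_iS$. Hence, for $n\ge1$, the set $A_n$ is dense and $A_n\subseteq\D_iA_n\subseteq A_{n+1}$ for all $i$.

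Write $X_j=G_1\times\dots\times G_j$. A \emph{tower above $j$} is a sequence $\mathcal T=(\cL_l)_{j<l\le k}$, where $\cL_l$ is a frame on $X_{l-1}$ with values in $\hat G_l$. Put
\[\nu_{\mathcal T}(x)=\max_{l>j}\max_{L\in\cL_l}|L(x_1,\dots,x_{l-1})(x_l)|.\]
On any line in a direction $i\le j$, the functions in this maximum form a $\T$-valued frame, so Lemma~\ref{smooth} applies to $\nu_{\mathcal T}$.

Call $Y\subseteq X_j$ \emph{$n$-good} if there are a tower $\mathcal T$ above $j$ and a noticeable $\rho$ such that $A_n$ contains every $x$ with $(x_1,\dots,x_j)\in Y$ and $\nu_{\mathcal T}(x)\le\rho$. Call $Y$ \emph{almost $n$-good} if, for every noticeable $\theta$, it becomes $n$-good after the removal of at most $\theta|X_j|$ points. The complexity and $\log\rho^{-1}$ may then depend polynomially on $\log\theta^{-1}$.

\begin{claim}\label{popular}
Let $Y,Y'\subseteq X_j$ be almost $n$-good, let $i\le j$ and let $\eta$ be noticeable. Then the set of $x\in X_j$ with at least $\eta|G_i|$ representations $x=y-_iy'$, where $y\in Y$ and $y'\in Y'$, is almost $(n+1)$-good.
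\end{claim}

\begin{proof}[Proof of the claim]
Remove sets of density $\theta\eta/8$ to make $Y$ and $Y'$ good, with a common $\mathcal T$ and $\rho$. Let $E_x\subseteq G_i$ consist of the coordinates $y'_i$ of the surviving representations of $x$. It has density at least $\eta/2$ for all but $\theta|X_j|/2$ of the points in question.

Choose $\rho_1$ so that, along a line, $\nu_{\mathcal T}\le\rho_1$ at two points implies $\nu_{\mathcal T}\le\rho$ at their sum. Take $\kappa$ from Lemma~\ref{smooth} for this radius. Choose a sample $Z$ in $G_i$ that equidistributes $E_x$ with error $\eta/4$ for all but $\theta|X_j|/2$ points $x$.

Let $\tilde x\in X$ lie above one of the remaining points $x$, with $\nu_{\mathcal T^Z}(\tilde x)$ sufficiently small. On the line through $\tilde x$, the set $\{\nu_{\mathcal T}\le\rho_1\}$ supports a $\kappa$-smooth measure, so it contains some $t\in E_x$. The points of this line with $i$th coordinates $t$ and $t+x_i$ both lie in $A_n$. Thus $\tilde x\in A_{n+1}$.
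\end{proof}

Suppose now that $Y\subseteq X_j$ is dense and $n$-good. We shall find a dense $(n+j+4)$-good subset of $X_{j-1}$. Starting from the $1$-good set $A_1\subseteq X_k$, it will follow that the one-point space $X_0$ is $n$-good for $n=1+\sum_{j\le k}(j+4)$, which is the assertion of the theorem. Write points of $X_j$ as $(x,g)\in X_{j-1}\times G_j$, and write $Y_x\subseteq G_j$ for the fibres of $Y$. Fourier transforms are taken in $g$.

\medskip
\noindent\textbf{Step 1.} If the density of $Y_x$ is at least half that of $Y$, put $v(x,g)=|Y_x\cap(Y_x+g)|/|Y_x|$. Otherwise put $v(x,g)=0$. Let $x^I$ be obtained from $x$ by setting the coordinates outside $I$ to zero, and define
\[f(x,g)=\E_{z\in X_{j-1}}\prod_{I\subseteq[j-1]}v(z+x^I,g).\]
Both $\hat v(x,\cdot)$ and $\hat f(x,\cdot)$ are non-negative, with total mass at most $1$. By the Cauchy--Schwarz inequality, $\E_x\hat f(x,0)\ge(\E_x\hat v(x,0))^{2^{j-1}}$. So $\hat f(x,0)$ is noticeable on a dense set $Y^1$.

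The function $f$ arises from $v$ by $j-1$ directional convolutions. If a convolution of $[0,1]$-valued functions is at least $\eta$ at a point, then both factors are at least $\eta/2$ for a proportion at least $\eta/2$ of its terms. By Claim~\ref{popular}, the set $\{f\ge\eta\}$ is therefore almost $(n+j)$-good for every noticeable $\eta$.

\medskip
\noindent\textbf{Step 2.} For each $x\in Y^1$, apply Theorem~\ref{sanders} to a dense set on which $f(x,\cdot)$ is noticeable. By two uses of Claim~\ref{popular}, we obtain Bohr sets such that $\bigcup_{x\in Y^1}\{x\}\times B(\Gamma_x;\rho_2)$ is almost $(n+j+2)$-good.

Put $w_x=w_{\Gamma_x,\rho_2}$. Let $\alpha$ be a noticeable lower bound for $\hat f(x,0)\hat w_x(0)$ on $Y^1$, and let
\[\Sigma_x=\{\xi\in\hat G_j:\hat f(x,\xi)\ge\alpha/8,\ \hat w_x(\xi)\ge\alpha/8\}.\]
For $g\in B(\Sigma_x;1/4)$, we have
\[\E_tf(x,g+t)w_x(t)=\sum_\xi\hat f(x,\xi)\hat w_x(\xi)e(\xi(g))\ge3\alpha/4.\]
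Indeed, the terms with $\xi\in\Sigma_x$ have non-negative real part, and the other terms contribute at most $\alpha/4$ in total. By Claim~\ref{popular}, the set $\bigcup_{x\in Y^1}\{x\}\times B(\Sigma_x;1/4)$ is almost $(n+j+3)$-good.

\medskip
\noindent\textbf{Step 3.} Since $\Sigma_x\subseteq\spn{\Gamma_x}$, Lemma~\ref{gens} gives $\phi_1(x),\dots,\phi_s(x)\in\Sigma_x$, with $s=d^{O(1)}$, such that $\Sigma_x\subseteq\spn{\phi_1(x),\dots,\phi_s(x)}_1$. We claim that $\phi=(\phi_1,\dots,\phi_s)$ is a Freiman multihomomorphism on a dense subset of $Y^1$.

Fix a direction $i<j$. Split the product defining $f$ according to whether $i\in I$. Then $\hat f(x,\cdot)=\E_z\,p*q$, where $p$ and $q$ are non-negative with total mass at most $1$. Apart from the coordinates other than the $i$th, $p$ depends only on $z_i+x_i$, and $q$ only on $z_i$. If $\xi\in\Sigma_x$, then $p*q(\xi)\ge\alpha/16$ for a proportion at least $\alpha/16$ of $z$. For these $z$,
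\[\xi\in\{p\ge\alpha/64\}+\{q\ge\alpha/64\},\]
and both summands have size at most $64/\alpha$.

Use independent points $z^1,\dots,z^s$ for $\phi_1(x),\dots,\phi_s(x)$. All $s$ inclusions then hold with noticeable probability. On a line in direction $i$ where the current set is dense, fix by averaging the differences $z_i^l-z_i^1$ and all the other coordinates of the $z^l$. Lemma~\ref{cs} now applies to $\phi$, with $x_i$ written as $(z_i^1+x_i)+(-z_i^1)$. Treating the directions in turn proves the claim.

Apply Theorem~\ref{multihom} to $\phi$, with target $\hat G_j^{\,s}$. Let $\cL_j$ consist of all coordinates of the maps in the resulting frame $\cL\cup\{\Phi\}$. Then $\Sigma_x\subseteq\spn{\cL_j(x)}$ on a dense set $Y^2$. For some noticeable $\rho_3$, the set
\[\bigcup_{x\in Y^2}\{x\}\times B(\cL_j(x);2\rho_3)\]
is therefore almost $(n+j+3)$-good.

\medskip
\noindent\textbf{Step 4.} It remains to recover the removed points. Put $B_x=B(\cL_j(x);\rho_3)$. Its density is at least $b=\rho_3^{|\cL_j|}$. Make the last displayed set good, with a tower $\mathcal T$, by removing so few points that the removed fibre $O_x$ has density at most $b/10$ for at least half of all $x\in Y^2$.

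Choose $\rho_1$ and $\kappa$ as in the proof of Claim~\ref{popular}. Choose a sample $Z$ in $G_j$ that equidistributes both $B_x$ and $O_x$ with error $b/10$, for all $x$ in a dense set $Y^3$ of these points. Let $x\in Y^3$ and $g\in B_x$. Under any $\kappa$-smooth measure, the event
\[t\in B_x,\qquad t\notin O_x,\qquad t+g\notin O_x\]
has probability at least $9b/10-4b/10>0$. As in the claim, it follows that $A_{n+j+4}$ contains every point above $(x,g)$ at which $\nu_{\mathcal T^Z}$ is sufficiently small. Thus $Y^3$ is $(n+j+4)$-good, with the tower obtained by adding $\cL_j$ to $\mathcal T^Z$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{vs}]
For $L\in\cL_j$, regard $\psi_L(x)=L(x_1,\dots,x_{j-1})(x_j)$ as an $\mathbb F_p$-valued function of the coordinates in $I(L)\cup\{j\}$. It suffices to show that each $\psi_L$ vanishes on a multilinear variety of polylogarithmic codimension in these coordinates. We use induction on the height.

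Intersect the varieties obtained for the maps of smaller height with types inside $I(L)$. By Definition~\ref{frame}, $\psi_L$ is multilinear on this intersection. The extension theorem of Gowers and Mili\'cevi\'c~\cite{GM3} states that a multilinear map on a multilinear variety of codimension $r$ agrees with a global multilinear map on a multilinear variety of codimension $O_{k,p}(r^{O_{k,p}(1)})$. Adding that global form to the equations gives the required variety. Since the height is $O_k(1)$, the codimension remains polylogarithmic.
\end{proof}

\end{document}
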